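\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{geometry}
\usepackage[T1]{fontenc}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{claim}[theorem]{Claim}
\DeclareMathOperator{\Lin}{Lin}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Loc}{Loc}
\DeclareMathOperator{\thick}{thick}
\DeclareMathOperator{\cofib}{cofib}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator*{\colim}{colim}
\newcommand{\Catp}{\operatorname{Cat}^{\mathrm{perf}}}
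\newcommand{\Lind}{\operatorname{Lin}^{\mathrm{dual}}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{Linear categories and faithfully flat descent}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove that dualizable stable $\infty$-categories descend along every faithfully flat ring map, whether or not the map is descendable. For a regular cardinal $\kappa$, the $\kappa$-compactly generated linear categories form an fpqc sheaf exactly when $\aleph_0<\kappa<\aleph_\omega$. Compactly generated categories descend along all faithfully flat maps of Noetherian rings, but not along a pro-Zariski cover of $\Spec k[x_1,x_2,\dots]$.
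\end{abstract}
\maketitle

\section{Introduction}
This paper studies which linear categories can be glued in the fpqc topology. Write $\Lin(A)$ for the $\infty$-category of presentable stable $\infty$-categories linear over a commutative ring $A$. By a theorem of Lurie, $\Lin$ has descent along a ring map exactly when that map is descendable. Lurie \cite[D.3.3.4]{SAG}, Mathew \cite{Mathew} and Bhatt--Scholze \cite[11.24]{BS} asked whether all faithfully flat maps are descendable, and Zelich \cite{Zelich1,Zelich2} and Aoki \cite{Aoki} showed that they are not. Their examples leave open whether descent fails for the categories that occur in geometry and $K$-theory, which are usually compactly generated or at least dualizable. Our main theorem is that dualizable categories always descend.

\begin{theorem}[See Theorem~\ref{theorem:dual}]\label{intro1}
For every faithfully flat ring map $A\to B$, base change is an equivalence
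\[\Lind(A)\simeq \Tot \Lind(B^{\bullet}),\]
where $\Lind\subset\Lin$ consists of the dualizable categories. The same is true if only strongly continuous functors are allowed as morphisms.
\end{theorem}

In particular, smooth, proper and invertible categories form fpqc sheaves (Corollary~\ref{corollary:smooth}). We can also say exactly where descent breaks down.

\begin{theorem}[See Corollary~\ref{corollary:range}]\label{intro2}
Let $\kappa$ be a regular cardinal. The $\kappa$-compactly generated linear categories form an fpqc sheaf on commutative rings if and only if $\aleph_0<\kappa<\aleph_\omega$.
\end{theorem}

Above $\aleph_\omega$, a non-zero category can be locally zero. Indeed, Theorem~\ref{theorem:ext} gives a faithfully flat map $A\to B$ of Boolean rings of cardinality $\aleph_\omega$ with $\Ext^i_A(B,A)=0$ for all $i$. This strengthens non-descendability, because a descendable algebra generates $D(A)$. The failure at $\kappa=\aleph_0$ has a different cause, and it disappears for Noetherian rings.

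\begin{theorem}[See Theorems~\ref{theorem:noeth} and~\ref{theorem:counter}]\label{intro3}
Small idempotent complete stable linear categories descend along every faithfully flat map of Noetherian rings, and so does the existence of a single generator.

On the other hand, for any field $k$ there is a dualizable category over $k[x_1,x_2,\dots]$ which is not compactly generated, but becomes so on a pro-Zariski cover.
\end{theorem}

Theorem~\ref{intro1} was known for descendable maps, and hence for covers with fewer than $\aleph_\omega$ generators and relations \cite[\S3]{Mathew}, \cite[\S D.3]{SAG}. To\"en \cite{Toen} showed that objects of a compactly generated category can be glued along fpqc covers, and that having a compact generator is local for the fppf topology; \'etale versions over ring spectra are in \cite{AG} and \cite[\S D.5]{SAG}. Theorem~\ref{intro3} removes finite presentation from To\"en's theorem for Noetherian rings, and shows that small stable categories do not form even a pro-\'etale sheaf in general. We do not know whether having a single compact generator is fpqc local over an arbitrary ring.

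Several of the methods are borrowed. The passage from small covers to arbitrary ones is the accessibility argument of Waterhouse \cite{Waterhouse} and Barwick--Haine \cite[\S1.4]{BH}. The good behaviour of $\aleph_1$-compactly generated categories is a theme of \cite{Efimov,Ramzi,Scholze}. Lemmas~\ref{lemma:rings}, \ref{lemma:tot} and~\ref{lemma:compacts} are known (for the last see \cite{Efimov}), and we prove them for convenience. The first smashing subcategory of a derived category not generated by compact objects is due to Keller \cite{Keller}. Section~\ref{section:large} uses the idea of Zelich and Aoki of taking orthogonal idempotents indexed by sets of sizes $\aleph_0,\aleph_1,\dots$.

\subsection*{Notation}
The following conventions and standard facts are used without further comment.
\begin{enumerate}
\item[(i)] Category means $\infty$-category, and tensor products of complexes are derived. We put $\Lin(A)=\mathrm{Mod}_{D(A)}(\mathrm{Pr}^L)$. We write $\Loc(-)$ and $\thick(-)$ for the localizing and thick subcategories generated by some objects. Every localizing subcategory of an $A$-linear category is stable under the action of $D(A)$.

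For an $A$-algebra $B$, the base change $\cC_B=\cC\otimes_A B$ is the category of $B$-modules in $\cC$. The functor $M\mapsto M_B$ has a conservative, colimit-preserving right adjoint, called restriction. If $B$ is a perfect $A$-complex, restriction preserves compact objects, since its own right adjoint is $B^\vee\otimes_A-$.

For $B$ flat over $A$, let $B^\bullet$ be the cosimplicial ring with $B^n=B^{\otimes_A(n+1)}$. A functor $F$ \emph{has descent along} $A\to B$ if $F(A)\to\Tot F(B^\bullet)$ is an equivalence. It is an \emph{fpqc sheaf} if it preserves finite products and has descent along all faithfully flat maps. The condition on products will always be clear.

\item[(ii)] For a regular cardinal $\kappa$, let $\cC^\kappa$ be the category of $\kappa$-compact objects of $\cC$, and let $\Lin_\kappa(A)\subset\Lin(A)$ be the full subcategory of $\kappa$-compactly generated categories. If $\cC$ is the colimit in $\mathrm{Pr}^L$ of a $\kappa$-filtered diagram of $\kappa$-compactly generated categories $\cC_i$, along functors preserving $\kappa$-compact objects, then $\cC^\kappa=\colim\cC_i^\kappa$ \cite[\S5.5.7]{HTT}. The functor $R\mapsto\cC_R$ takes filtered colimits of $A$-algebras to colimits in $\mathrm{Pr}^L$ \cite[\S4.8.5]{HA}. Hence $R\mapsto(\cC_R)^\kappa$ preserves $\kappa$-filtered colimits when $\cC\in\Lin_\kappa(A)$.

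Through $\Ind$, the category $\Catp(A)$ of small idempotent complete stable $A$-linear categories is identified with the subcategory of $\Lin_{\aleph_0}(A)$ whose morphisms preserve compact objects.

\item[(iii)] A morphism of $\Lin(A)$ is \emph{strongly continuous} if its right adjoint preserves colimits. The right adjoint is then $A$-linear, so the adjunction is compatible with base change. A strongly continuous functor preserves $\kappa$-compact objects for all $\kappa$. Conversely, a morphism with compactly generated source which preserves compact objects is strongly continuous. For $\cC\in\Lin(A)$ the following are equivalent \cite[\S D.7]{SAG}, \cite[\S1]{Efimov}:
\begin{enumerate}
\item[(a)] $\cC$ is a dualizable object of $\Lin(A)$;
\item[(b)] there is a fully faithful, strongly continuous morphism $\cC\to\cM$ in $\Lin(A)$ with $\cM$ compactly generated;
\item[(c)] $\cC$ is $\aleph_1$-compactly generated, and $\colim\colon\Ind(\cC^{\aleph_1})\to\cC$ has a left adjoint $\hat y$.
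\end{enumerate}
Condition (c) does not involve $A$. Strongly continuous functors between dualizable categories commute with $\hat y$, in the sense that the canonical exchange map is an equivalence. We write $\Lind(A)\subset\Lin(A)$ for the full subcategory of dualizable categories.

\item[(iv)] A map $A\to B$ is \emph{descendable} if $A\in\thick(B^{\otimes_A m}:m\ge1)$. In that case $\Lin$ has descent along it, and $\cC\simeq\Tot\cC_{B^\bullet}$ for all $\cC\in\Lin(A)$. A faithfully flat algebra with at most $\aleph_n$ generators and relations, for some finite $n$, is descendable. See \cite[\S3]{Mathew} and \cite[\S D.3]{SAG}.
\end{enumerate}

\section{Dualizable categories and flat descent}\label{section:dual}
In this section $\kappa$ is an uncountable regular cardinal.

\begin{definition}
An $A$-module or a commutative $A$-algebra is \emph{$\kappa$-small} if it has a presentation with fewer than $\kappa$ generators and relations.

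Let $F$ be a functor from commutative $A$-algebras to presentable stable categories and colimit-preserving functors. We call $F$ \emph{$\kappa$-bounded} if every $F(R)$ is $\kappa$-compactly generated, the transition functors preserve $\kappa$-compact objects, and $R\mapsto F(R)^\kappa$ preserves $\kappa$-filtered colimits.
\end{definition}

A $\kappa$-small algebra is $\kappa$-small as a module. By Lazard's theorem, a flat module is a $\kappa$-filtered colimit of modules which are filtered colimits of fewer than $\kappa$ finite free modules. A $\kappa$-small flat module is a retract of one of these, so it is $\kappa$-compact in $D(A)$.

\begin{example}\label{example:bounded}
Both of the following are consequences of Notation (ii).
\begin{enumerate}
\item[(i)] For $\cC\in\Lin_\kappa(A)$, the functor $R\mapsto\cC_R$ is $\kappa$-bounded.
\item[(ii)] For $\cC\in\Lin_{\aleph_1}(A)$, the functor $R\mapsto\Ind((\cC_R)^{\aleph_1})$ is $\aleph_1$-bounded. Here we use (i) and the fact that $\Ind$ takes filtered colimits of small stable categories to colimits in $\mathrm{Pr}^L$.
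\end{enumerate}
\end{example}

For bounded functors, descent can be tested on small covers.

\begin{proposition}\label{proposition:bounded}
Suppose that a $\kappa$-bounded functor $F$ has descent along $A\to B$ for every $\kappa$-small faithfully flat $A$-algebra $B$. Then it has descent along every faithfully flat map $A\to B$.
\end{proposition}

\begin{proof}
Use Lemma~\ref{lemma:rings} to write $B$ as a $\kappa$-filtered colimit of $\kappa$-small faithfully flat algebras $B_i$. Then $B^n=\colim_iB_i^n$ for each $n$. By Lemma~\ref{lemma:tot}, the colimit-preserving functor $F(A)\to\Tot F(B^\bullet)$ goes between $\kappa$-compactly generated categories and preserves $\kappa$-compact objects. It is therefore enough to check that it is an equivalence on those objects. Totalization is a countable limit, so it commutes with $\kappa$-filtered colimits of small categories. Applying Lemma~\ref{lemma:tot} to $B$ and to each $B_i$, we get
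\[(\Tot F(B^\bullet))^\kappa=\Tot\bigl(\colim_i F(B_i^\bullet)^\kappa\bigr)=\colim_i\,(\Tot F(B_i^\bullet))^\kappa=F(A)^\kappa.\qedhere\]
\end{proof}

We now supply the two lemmas quoted in the proof.

\begin{lemma}\label{lemma:rings}
Every faithfully flat $A$-algebra $B$ is a $\kappa$-filtered colimit of $\kappa$-small faithfully flat $A$-algebras.
\end{lemma}

\begin{proof}
The category $I$ of $\kappa$-small $A$-algebras with a map to $B$ is $\kappa$-filtered, and its colimit is $B$. A flat member of $I$ is faithfully flat, because $\Spec B\to\Spec A$ is surjective. So it suffices to show that each $B_0\in I$ maps to a flat member of $I$.

The module map $B_0\to B$ factors through a $\kappa$-small flat module $F_0$, and $F_0\to B$ factors through some $B_1\in I$. After moving $B_1$ further along $I$, the composite $B_0\to F_0\to B_1$ is a morphism of $I$. Repeating this gives $B_0\to F_0\to B_1\to F_1\to\cdots$. The algebra $\colim B_j=\colim F_j$ is flat and belongs to $I$.
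\end{proof}

\begin{lemma}\label{lemma:tot}
Let $\cC^\bullet$ be a cosimplicial diagram of $\kappa$-compactly generated stable categories, whose transition functors $\alpha_*$ preserve colimits and $\kappa$-compact objects. Then $\Tot\cC^\bullet$ is $\kappa$-compactly generated, and an object of it is $\kappa$-compact if and only if all its components are.
\end{lemma}

\begin{proof}
Let $\cL$ be the category of all sections of the associated cocartesian fibration over $\Delta$. An object consists of objects $X^n\in\cC^n$ and coherent maps $\alpha_*X^m\to X^n$ for $\alpha\colon[m]\to[n]$. This category is presentable and stable, and its colimits are computed termwise. Call $X$ \emph{small} if every $X^n$ is $\kappa$-compact.

The space $\Map_\cL(X,Y)$ is a countable limit of spaces $\Map(\alpha_*X^m,Y^n)$, so small objects are $\kappa$-compact. The left adjoint of evaluation at $[m]$ sends $P$ to the section $[n]\mapsto\bigoplus_{\alpha\colon[m]\to[n]}\alpha_*P$, so small objects generate $\cL$. They are closed under $\kappa$-small colimits, and hence every object of $\cL$ is a $\kappa$-filtered colimit of small ones.

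Now $\Tot\cC^\bullet$ is the kernel of the colimit-preserving functor
\[\Phi\colon\cL\to\prod_{\alpha\colon[m]\to[n]}\cC^n,\qquad X\mapsto\bigl(\cofib(\alpha_*X^m\to X^n)\bigr)_\alpha.\]
The product is countable, so $\Phi$ takes small objects to $\kappa$-compact objects. Suppose $\Phi(X)=0$, and let $P_0\to X$ be a map from a small object. It factors as $P_0\to P_1\to X$, where $P_1$ is small and $\Phi(P_0)\to\Phi(P_1)$ is zero. By iterating, we factor it through $\colim_jP_j$, which is small and killed by $\Phi$.

Thus every non-zero object of $\Tot\cC^\bullet$ receives a non-zero map from a small object of $\Tot\cC^\bullet$. These small objects are therefore $\kappa$-compact generators. Being closed under shifts, retracts and $\kappa$-small colimits, they are all the $\kappa$-compact objects.
\end{proof}

Applied to Example~\ref{example:bounded}(i), the proposition gives the positive part of Theorem~\ref{intro2}.

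\begin{theorem}\label{theorem:kappa}
Let $\kappa=\aleph_n$ with $1\le n<\omega$, and let $A\to B$ be faithfully flat.
\begin{enumerate}
\item[(i)] Base change $\Lin_\kappa(A)\to\Tot\Lin_\kappa(B^\bullet)$ is an equivalence, with inverse $\cC^\bullet\mapsto\Tot\cC^\bullet$.
\item[(ii)] A morphism $G$ of $\Lin_\kappa(A)$ is strongly continuous if and only if $G_B$ is.
\end{enumerate}
\end{theorem}

\begin{proof}
For (i), note that base change $\Lin(A)\to\Tot\Lin(B^\bullet)$ has right adjoint $\cC^\bullet\mapsto\Tot\cC^\bullet$. The transition functors of a descent datum are extensions of scalars, so they preserve $\kappa$-compact objects. By Lemma~\ref{lemma:tot}, the adjunction restricts to $\kappa$-compactly generated categories.

Since $D(B)$ is dualizable in $\Lin(A)$, the functor $-\otimes_AB$ preserves limits. Hence
\[(\Tot\cC^\bullet)\otimes_AB\simeq\Tot(\cC^\bullet\otimes_AB)\simeq\Tot\cC^{\bullet+1}\simeq\cC^0,\]
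where the last step holds because $\cC^0\to\cC^{\bullet+1}$ is split. So the counit is an equivalence.

The unit is $\cC\to\Tot\cC_{B^\bullet}$. If $B$ is $\kappa$-small, it is descendable and the unit is an equivalence. Proposition~\ref{proposition:bounded} and Example~\ref{example:bounded}(i) extend this to all $B$.

For (ii), suppose $G_B$ is strongly continuous. Then so is each $G_{B^m}$, and the right adjoints commute with the cosimplicial transition functors. Therefore $G=\Tot G_{B^\bullet}$ has a right adjoint which is computed termwise \cite[4.7.4.18]{HA}, and this right adjoint preserves colimits. The converse is part of Notation (iii).
\end{proof}

A descent datum of dualizable categories thus comes from a unique $\cC\in\Lin_{\aleph_1}(A)$. To see that $\cC$ is dualizable, we descend the functor $\hat y$.

\begin{theorem}\label{theorem:dual}
Let $A\to B$ be faithfully flat. If $\cC\in\Lin_{\aleph_1}(A)$ and $\cC_B$ is dualizable, then $\cC$ is dualizable. Consequently $\Lind$ is an fpqc sheaf, and so is its subfunctor with only the strongly continuous morphisms.
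\end{theorem}

\begin{proof}
Put $F(R)=\Ind((\cC_R)^{\aleph_1})$. We first show that $F$ has descent along $A\to B$. By Proposition~\ref{proposition:bounded} and Example~\ref{example:bounded}(ii), we may assume for this step that $B$ is $\aleph_1$-small. It is then descendable, and $\aleph_1$-compact in $D(A)$. Let $G\colon F(A)\to F(B)$ be the transition functor. By the dual of \cite[4.7.5.3]{HA}, it suffices to check that:
\begin{enumerate}
\item[(a)] the coface functors $d^0\colon F(B^m)\to F(B^{m+1})$, for $m\ge-1$ and $B^{-1}=A$, have right adjoints compatible with the cosimplicial transition functors;
\item[(b)] $G$ is conservative and preserves totalizations of $G$-split cosimplicial objects.
\end{enumerate}

Restriction along $d^0\colon B^m\to B\otimes_AB^m$ preserves $\aleph_1$-compact objects, since it preserves colimits and takes an induced object to $B\otimes_AM$. So the adjunctions between extension and restriction, together with their base change equivalences, restrict to $\aleph_1$-compact objects. Applying $\Ind$ gives (a).

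For (b) we use the argument of \cite[\S3]{Mathew}. Each $N\in D(A)^{\aleph_1}$ defines an endofunctor $T_N=\Ind(N\otimes_A-)$ of $F(A)$, and $T_N$ is exact in $N$. By descendability, the identity $T_A$ lies in the thick subcategory generated by the functors $T_{B^m}$, $m\ge0$. Each of these factors through $G$ by an exact functor. It follows that $G$ is conservative. If $X^\bullet$ is $G$-split, then each $T_{B^m}X^\bullet$ is split, so its tower of partial totalizations is pro-constant. Pro-constant towers form a thick subcategory, so the tower of $X^\bullet$ is also pro-constant. Its limit is then preserved by every exact functor. This proves (b).

Return to an arbitrary $B$. The functors $\colim\colon F(B^m)\to\cC_{B^m}$ form a map of cosimplicial categories. By the step just proved and Theorem~\ref{theorem:kappa}, its totalization is $\colim\colon\Ind(\cC^{\aleph_1})\to\cC$. Each $\cC_{B^m}$ is dualizable, so each term of the map has a left adjoint $\hat y$. These commute with the transition functors, which are strongly continuous. Hence the totalization has a left adjoint \cite[4.7.4.18]{HA}, and $\cC$ is dualizable. The last assertion now follows from Theorem~\ref{theorem:kappa}.
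\end{proof}

Recall that a dualizable $A$-linear category is \emph{smooth} if its coevaluation is strongly continuous, and \emph{proper} if its evaluation is. It is \emph{invertible} if its evaluation is an equivalence.

\begin{corollary}\label{corollary:smooth}
The smooth, the proper and the invertible categories each form an fpqc subsheaf of $\Lind$.
\end{corollary}

\begin{proof}
Evaluation and coevaluation are morphisms of $\Lind(A)$, and their formation commutes with base change. Apply Theorems~\ref{theorem:kappa} and~\ref{theorem:dual}.
\end{proof}

\section{Compact generation and flat descent}\label{section:compact}
By Theorem~\ref{theorem:dual}, a descent datum of compactly generated categories always glues to a dualizable category. What remains is whether the glued category has enough compact objects.

\begin{theorem}\label{theorem:noeth}
Let $A$ be Noetherian and $A\to B$ faithfully flat. Assume that $B$ is Noetherian or that $A$ is regular.
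\begin{enumerate}
\item[(i)] If $\cC\in\Lin_{\aleph_1}(A)$ and $\cC_B$ is compactly generated, then $\cC$ is compactly generated. If $\cC_B$ has a single compact generator, then so does $\cC$.
\item[(ii)] Base change is an equivalence $\Catp(A)\simeq\Tot\Catp(B^\bullet)$.
\end{enumerate}
\end{theorem}

The proof is a reduction to field extensions. We need two facts about compact objects in a dualizable category.

\begin{lemma}\label{lemma:compacts}
Let $A$ be any commutative ring and $\cC\in\Lind(A)$.
\begin{enumerate}
\item[(i)] The functor $R\mapsto(\cC_R)^{\aleph_0}$ preserves filtered colimits of $A$-algebras.
\item[(ii)] The quotient $\cC/\Loc(\cC^{\aleph_0})$ is dualizable and has no non-zero compact object.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a strongly continuous embedding $\cC\subset\cM$ with $\cM$ compactly generated. The projection $\cM\to\cM/\cC$ is strongly continuous, and its target is compactly generated. For every $R$, the category $(\cC_R)^{\aleph_0}$ is the kernel of $(\cM_R)^{\aleph_0}\to((\cM/\cC)_R)^{\aleph_0}$. Kernels commute with filtered colimits, so (i) follows from Notation (ii).

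For (ii), put $\cT=\Loc(\cC^{\aleph_0})$, which is generated by compact objects of $\cM$. Identify $\cM/\cT$ with the right orthogonal $\cT^\perp$, and $\cC/\cT$ with $\cC\cap\cT^\perp$. The right adjoint $\cM\to\cC$ preserves $\cT^\perp$. So $\cC/\cT$ embeds strongly continuously in the compactly generated category $\cM/\cT$, and it is dualizable.

Let $P$ be compact in $\cC/\cT$, and hence in $\cM/\cT$. By the Neeman--Thomason localization theorem \cite[Theorem~2.1]{Neeman}, $P\oplus P[1]$ is the image of a compact object $N\in\cM$. Then $N$ is an extension of $P\oplus P[1]$ by an object of $\cT$, so $N\in\cC$. Being compact, it lies in $\cT$. Thus $P=0$.
\end{proof}

\begin{lemma}\label{lemma:field}
Let $k\to L$ be a field extension and $\cC\in\Lind(k)$. If $\cC_L$ is compactly generated, then so is $\cC$.
\end{lemma}

\begin{proof}
Let $P\in\cC_L$ be compact. By Lemma~\ref{lemma:compacts}(i), it comes from a compact object $P_0\in\cC_R$ for some finitely generated $k$-algebra $R\subset L$. The category $\cC_{R\otimes_kL}$ is generated by the compact objects $R\otimes_kG$ with $G\in(\cC_L)^{\aleph_0}$. Hence $P_0\otimes_kL\in\thick(R\otimes_kG)$ for a single such $G$.

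Apply Lemma~\ref{lemma:compacts}(i) again, this time to the second tensor factor. We find a finitely generated $k$-algebra $S\subset L$ and a compact object $G_0\in\cC_S$ such that
\[P_0\otimes_kS\in\thick(R\otimes_kG_0)\quad\text{in }\cC_{R\otimes_kS}.\]
Choose a map $S\to k'$ to a finite field extension of $k$. The restriction $G'\in\cC$ of $G_0\otimes_Sk'$ is compact. Base change the displayed relation to $R\otimes_kk'$ and restrict it to $R$. This gives $P_0\in\thick(R\otimes_kG')$, and so $P\in\thick(G'_L)$.

Thus $\cC_L$ is generated by base changes of compact objects of $\cC$. If $M\in\cC$ is right orthogonal to all compact objects, it follows that $M_L=0$. The restriction of $M_L$ is a sum of copies of $M$, so $M=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:noeth}]
Let $\cC$ be as in (i). It is dualizable by Theorem~\ref{theorem:dual}. Suppose that $\cQ=\cC/\Loc(\cC^{\aleph_0})$ is non-zero. Its base change $\cQ_B$ is the quotient of $\cC_B$ by a subcategory generated by compact objects. With Lemma~\ref{lemma:compacts}(ii), this shows:
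\begin{equation}\tag{$*$}
\cQ\ne0\text{ is dualizable},\qquad\cQ^{\aleph_0}=0,\qquad\cQ_B\text{ is compactly generated}.
\end{equation}
We derive a contradiction in three steps.

\emph{Step 1: reduction to a single prime.} For a closed subset $Z\subset\Spec A$, let $\Gamma_Z\cQ\subset\cQ$ consist of the objects supported on $Z$. The inclusion is strongly continuous, with right adjoint $R\Gamma_Z(A)\otimes_A-$. The category $(\Gamma_Z\cQ)_B$ is generated by the tensor products of compact objects of $\cQ_B$ with a Koszul complex for $Z$. So $\Gamma_Z\cQ$ satisfies $(*)$ whenever it is non-zero. Choose $Z$ minimal with $\Gamma_Z\cQ\neq0$, and replace $\cQ$ by $\Gamma_Z\cQ$.

Let $\fp$ be the radical ideal of $Z$, and let $M\in\cQ$. For $f\in\fp$ we have $M[1/f]=0$. For $f\notin\fp$, the cone of $f$ on $M$ is supported on $Z\cap V(f)$, so $f$ acts invertibly by minimality. Hence $\fp$ is prime, and $M\simeq R\Gamma_\fp(A_\fp)\otimes_AM$.

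Let $\widehat A$ be the completion of $A_\fp$. The complex $R\Gamma_\fp(A_\fp)$ is unchanged by $-\otimes_A\widehat A$, so $\cQ\to\cQ_{\widehat A}$ is an equivalence. Replace $A$ by $\widehat A$. If $B$ is Noetherian, replace it by its completed local ring at a prime over $\fp$; otherwise replace it by $B\otimes_A\widehat A$. Now $(A,\fm,k)$ is complete local, $B$ is faithfully flat over it, $(*)$ holds, and all objects of $\cQ$ are supported at $\fm$. Write $A$ as a quotient of a complete regular local ring $P$, taking $P=A$ if $A$ is regular. We regard $\cQ$ as a $P$-linear category.

\emph{Step 2: $\cQ\otimes_PL$ is compactly generated for some field extension $L$ of $k$.} If $A$ is regular, take a residue field of $B$ at a prime over $\fm$. Otherwise $B$ is a complete Noetherian local ring, and we let $L$ be its residue field. By \cite[Theorem~1.1]{AFH}, the local map $P\to B$ has a Cohen factorization $P\to P'\to B$. This means that $P'$ is a complete Noetherian local ring, $P\to P'$ is flat with regular closed fibre, and $P'\to B$ is surjective. In particular $P'$ is regular.

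The ring $A'=A\otimes_PP'$ is flat over $A$, has regular closed fibre, and surjects onto $B$. Since $B$ is flat over $A$, the complex
\[B\otimes^{\mathbf L}_{A'}L\simeq(B/\fm B)\otimes^{\mathbf L}_{A'/\fm A'}L\]
is bounded. So $B$ is a perfect $A'$-complex.

Put $\cQ'=\cQ\otimes_AA'=\cQ\otimes_PP'$. The restrictions of compact objects of $\cQ_B$ are compact in $\cQ'$; let $\cT$ be the localizing subcategory they generate. It contains $M\otimes_{A'}B$ for all $M\in\cQ'$. The complex $A'\otimes^{\mathbf L}_{P'}L$ is bounded with $L$-vector spaces as cohomology, so it lies in $\Loc(B)\subset D(A')$. Hence $\cT$ also contains $M\otimes_{P'}L$ for all $M\in\cQ'$.

If $X\in\cQ'\otimes_{P'}L$ has restriction $M\in\cQ'$, then $M$ is a retract of $M\otimes_{P'}L$, so $M\in\cT$. Suppose that $X$ is right orthogonal to the base changes of the compact generators of $\cT$. Then $M\in\cT\cap\cT^\perp$, so $X=0$. These base changes are therefore compact generators of $\cQ'\otimes_{P'}L=\cQ\otimes_PL$.

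\emph{Step 3: the contradiction.} By Lemma~\ref{lemma:field}, $\cQ\otimes_Pk$ is compactly generated. As $k$ is perfect over $P$, the conservative restriction functor $\cQ\otimes_Pk\to\cQ$ preserves compact objects. By $(*)$, this forces $\cQ\otimes_Pk=0$. But every $M\in\cQ$ satisfies $M\simeq R\Gamma_{\fm_P}(P)\otimes_PM$, and $R\Gamma_{\fm_P}(P)\in\Loc(k)$. So $\cQ=0$, contrary to $(*)$.

We have shown that $\cC$ is compactly generated. Return to the original rings. If $G$ is a compact generator of $\cC_B$, then $G\in\thick(N_B)$ for some compact $N\in\cC$. The category $\cC/\Loc(N)$ is compactly generated and becomes zero over $B$, so it is zero by Theorem~\ref{theorem:kappa}(i). This finishes (i). Part (ii) follows from (i) and both parts of Theorem~\ref{theorem:kappa}.
\end{proof}

Step 1 used the descending chain condition on closed subsets. The next example shows that the theorem fails for a polynomial ring in infinitely many variables.

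\begin{example}\label{example:order}
Let $k$ be a field, put $t=x(x-1)$, and consider the non-commutative ring
\[\Lambda=\begin{pmatrix}k[x]&k[x]\\ t\,k[x]&k[x]\end{pmatrix}\subset M_2(k[x]).\]
It is free over $k[x]$ on the two diagonal idempotents $e_0,e_1$ and two elements $u=e_0ue_1$, $v=e_1ve_0$, which satisfy $uv+vu=t$. For $\delta,\eps\in\{0,1\}$, let $\chi_{\delta,\eps}\colon\Lambda\to k$ be the character with $x\mapsto\delta$ and $e_\eps\mapsto1$. The left module $\Lambda/(x-\delta)$ has length four, and its composition factors are given by $\chi_{\delta,0}$ and $\chi_{\delta,1}$.

For $n\ge1$ take a copy $\Lambda_n$ of $\Lambda$, with elements $x_n,t_n,e_{n,\eps},u_n,v_n$. With tensor products over $k$, set
\[A=k[x_1,x_2,\dots],\qquad R=\bigotimes_{n\ge1}\Lambda_n,\qquad B=\bigotimes_{n\ge1}\Bigl(k\bigl[x_n,\tfrac1{x_n-1}\bigr]\times k\bigl[x_n,\tfrac1{x_n}\bigr]\Bigr).\]
The map $\Spec B\to\Spec A$ is a sequential limit of Zariski covers. So $A\to B$ is faithfully flat and countably presented, and hence descendable. Let $b_{n,0},b_{n,1}\in B$ be the idempotents $(1,0),(0,1)$ of the $n^{\text{th}}$ factor. Thus $x_n-\eps$ is invertible on $b_{n,1-\eps}B$.

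Let $D(R)$ be the derived category of right $R$-modules, and define $\cQ\in\Lin(A)$ by
\[\cQ=\Loc\bigl(P_{n,\eps}:n\ge1,\ \eps\in\{0,1\}\bigr)\subset D(R),\qquad P_{n,\eps}=e_{n,\eps}R\Bigl[\frac1{x_{n+1}-\eps}\Bigr].\]
The shift from $n$ to $n+1$ in this formula is the point of the construction.
\end{example}

\begin{theorem}\label{theorem:counter}
In Example~\ref{example:order}, $\cQ_B$ is compactly generated, while $\cQ$ is dualizable but not compactly generated. Neither $\Lin_{\aleph_0}$ nor $\Catp$ has descent along $A\to B$.
\end{theorem}

\begin{proof}
Put $R_B=R\otimes_AB$. Then $\cQ_B$ is the localizing subcategory of $D(R_B)$ generated by the modules $P_{n,\eps}\otimes_AB$. Each of these has the finitely generated projective summand
\[G_{n,\eps}=b_{n+1,1-\eps}\,e_{n,\eps}R_B.\]
We show that the $G_{n,\eps}$ generate $\cQ_B$. Let $M\in\cQ_B$ be right orthogonal to all their shifts, and put $H=H^*(M)$. The idempotents $b_{n+1,1}e_{n,0}$ and $b_{n+1,0}e_{n,1}$ kill $H$. So $e_{n,\eps}$ acts on $H$ as the central idempotent $b_{n+1,\eps}$. It follows that $u_n$ and $v_n$ kill $H$, and therefore so does $t_n$, for every $n\ge1$.

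On $He_{n,\eps}=Hb_{n+1,\eps}$, the factor $x_{n+1}-(1-\eps)$ of $t_{n+1}$ is invertible. Hence the other factor $x_{n+1}-\eps$ acts as zero. Now $\RHom_{R_B}(P_{n,\eps}\otimes_AB,M)$ is the homotopy limit of $Me_{n,\eps}$ along multiplication by $x_{n+1}-\eps$, so it vanishes. This holds for all $n$ and $\eps$, and so $M=0$.

Thus $\cQ_B$ is generated by perfect $R_B$-complexes. Since $A\to B$ is descendable, $\cQ\simeq\Tot\cQ_{B^\bullet}$. This is dualizable by Lemma~\ref{lemma:tot} and Theorem~\ref{theorem:dual}.

\begin{claim}
Every compact object $N$ of $\cQ$ satisfies $N\otimes_A\Frac(A)=0$.
\end{claim}

\begin{proof}
The object $N_B$ is compact in $\cQ_B$, so it is perfect over $R_B$. Apply Theorem~\ref{theorem:kappa}(ii) to the functor $-\otimes_AN\colon D(A)\to D(R)$. It shows that $N$ is perfect over $R$. Hence $N$ is induced from a perfect complex $N'$ over $\Lambda_1\otimes\dots\otimes\Lambda_r$ for some $r$.

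For $0\le m\le r$ and $\xi=(\xi_1,\dots,\xi_{m+1})\in\{0,1\}^{m+1}$, put
\[N_\xi=N'\otimes^{\mathbf L}_{\Lambda_1\otimes\dots\otimes\Lambda_m}k,\]
where $\Lambda_i$ acts on $k$ through $\chi_{\xi_i,\xi_{i+1}}$. This is a perfect complex over $\Lambda_{m+1}\otimes\dots\otimes\Lambda_r$, and so over $k[x_{m+1},\dots,x_r]$. We prove by descending induction on $m$ that its support is a proper closed subset of $\mathbb A^{r-m}_k$.

Suppose $m=r$. Extend $\xi$ to an infinite sequence, and let $R\to k$ be the character $\bigotimes_i\chi_{\xi_i,\xi_{i+1}}$. For each $n$ and $\eps$, this character kills $x_{n+1}-\eps$ if $\xi_{n+1}=\eps$, and kills $e_{n,\eps}$ otherwise. So $P_{n,\eps}\otimes^{\mathbf L}_Rk=0$. As $N\in\cQ$, we get $N_\xi=N\otimes^{\mathbf L}_Rk=0$.

Assume the assertion for some $m\ge1$, and let $\xi=(\xi_1,\dots,\xi_m)$. The derived restriction of $N_\xi$ to the hyperplane $x_m=\xi_m$ is
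\[N_\xi\otimes^{\mathbf L}_{\Lambda_m}\Lambda_m/(x_m-\xi_m).\]
It has a finite filtration with graded pieces $N_{(\xi,0)}$ and $N_{(\xi,1)}$. By induction, both vanish at the generic point of the hyperplane. Since $N_\xi$ is perfect over $k[x_m,\dots,x_r]$, its support is a closed set missing that point. This completes the induction, and the case $m=0$ is the claim.
\end{proof}

Since $P_{1,0}\otimes_A\Frac(A)\ne0$, the compact objects do not generate $\cQ$. Finally, by descendability any category giving rise to the descent datum $\cQ_{B^\bullet}$ is equivalent to $\cQ$. So this datum is effective neither for $\Lin_{\aleph_0}$ nor for $\Catp$.
\end{proof}

\section{Locally zero categories}\label{section:large}
We turn to cardinals above $\aleph_\omega$.

\begin{theorem}\label{theorem:ext}
There is a faithfully flat map $A\to B$ of Boolean rings of cardinality $\aleph_\omega$ such that $\RHom_A(B,A)=0$.
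\end{theorem}

The cardinality cannot be lowered, by Notation (iv). No example has $A$ Noetherian, by \cite[Corollary~3.1]{CI}.

\begin{proof}
Let $k=\mathbb F_2$; unadorned tensor products are over $k$. For an infinite set $S$, let $E(S)$ be the ring of functions $S\to k$ which are constant outside a finite set. For each $n\ge0$, choose sets $S_n',S_n'',T_n$ of cardinality $\aleph_n$. Restriction of functions gives an injection
\[A_n=E(S'_n\amalg S''_n)^{\otimes T_n}\longrightarrow B_n=\bigl(E(S'_n)\times E(S''_n)\bigr)^{\otimes T_n}.\]
Put $A=\bigotimes_nA_n$ and $B=\bigotimes_nB_n$. The map $A\to B$ is an injection of Boolean rings of cardinality $\aleph_\omega$, so it is faithfully flat.

Write $A_{<n}$ and $B_{<n}$ for the tensor products of the factors with index less than $n$. For a $k$-vector space $V$, set
\[K_n(V)=\RHom_{A_{<n}}(B_{<n},A_{<n}\otimes V).\]
The $A_{<n}$-module $B_{<n}$ has a resolution by free modules of rank less than $\aleph_n$. So the functors $H^qK_n$ preserve $\aleph_n$-filtered colimits.

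We show by induction that $H^qK_n=0$ for $q<n$. This is clear for $n=0$. By adjunction,
\[K_{n+1}(V)\simeq\RHom_{A_n}\bigl(B_n,K_n(A_n\otimes V)\bigr).\]
By induction this complex lies in degrees $\ge n$, and its cohomology in degree $n$ is
\[\Hom_{A_n}\bigl(B_n,H^nK_n(A_n\otimes V)\bigr).\]
This group vanishes by Lemma~\ref{lemma:hom}, applied to $\Phi=H^nK_n(-\otimes V)$.

Finally, $B=\colim_n(B_{<n}\otimes_{A_{<n}}A)$. So $\RHom_A(B,A)$ is the homotopy limit of the complexes $K_n(\bigotimes_{i\ge n}A_i)$. In any fixed degree their cohomology is eventually zero, and the limit vanishes by the Milnor sequence.
\end{proof}

The gaps between the cardinals enter through the following lemma.

\begin{lemma}\label{lemma:hom}
Let $\Phi$ be a $k$-linear endofunctor of $k$-vector spaces which preserves $\aleph_n$-filtered colimits. Let $A_n$ act on $\Phi(A_n)$ by functoriality. Then $\Hom_{A_n}(B_n,\Phi(A_n))=0$.
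\end{lemma}

\begin{proof}
If $f$ is such a homomorphism, then so is $f(b\cdot-)$ for any $b\in B_n$. It is therefore enough to show that $f(1)=0$.

Each element of $\Phi(V)$ comes from a subspace of $V$ of dimension less than $\aleph_n$. For $V=A_n$, such a subspace involves fewer than $\aleph_n$ tensor factors. So we can single out one factor $E=E(S_n'\amalg S_n'')$ and write $A_n=E\otimes A'$, in such a way that $f(1)$ comes from an element $y\in\Phi(A')$. Put $\Psi=\Phi(-\otimes A')$. For $s\in S'_n\amalg S''_n$, let $\ev_s\colon E\to k$ be evaluation at $s$, and let $\delta_s\in E$ be the characteristic function of $\{s\}$. Then $\Psi(\ev_s)f(1)=y$ for all $s$.

Let $z\in B_n$ be the idempotent $(1,0)$ in the chosen factor. The element $f(z)\in\Psi(E)$ comes from a subspace $W\subset E$ of dimension less than $\aleph_n$. All functions in $W$ are constant outside one set of cardinality less than $\aleph_n$. So there are $s'\in S'_n$ and $s''\in S''_n$ with $\ev_{s'}=\ev_{s''}$ on $W$.

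In $B_n$ we have $\delta_{s'}z=\delta_{s'}$ and $\delta_{s''}z=0$. Hence $\delta_{s'}f(z)=\delta_{s'}f(1)$ and $\delta_{s''}f(z)=0$. As $\ev_s$ is unchanged by precomposition with multiplication by $\delta_s$, we obtain
\[y=\Psi(\ev_{s'})f(1)=\Psi(\ev_{s'})f(z)=\Psi(\ev_{s''})f(z)=0.\qedhere\]
\end{proof}

Putting the three ranges together gives Theorem~\ref{intro2}.

\begin{corollary}\label{corollary:range}
For a regular cardinal $\kappa$, the functor $\Lin_\kappa$ is an fpqc sheaf if and only if $\aleph_0<\kappa<\aleph_\omega$. If $\kappa>\aleph_\omega$, there are a faithfully flat map $A\to B$ and a non-zero $\cC\in\Lin_\kappa(A)$ with $\cC_B=0$.
\end{corollary}

\begin{proof}
Theorem~\ref{theorem:kappa} treats $\aleph_0<\kappa<\aleph_\omega$, and Theorem~\ref{theorem:counter} treats $\kappa=\aleph_0$. Since $\aleph_\omega$ is singular, the remaining case is $\kappa>\aleph_\omega$.

Take $A\to B$ from Theorem~\ref{theorem:ext}, and let $\cC=D(A)/\Loc(B)$. This category is $\kappa$-compactly generated because $B$ is $\kappa$-compact. It is non-zero because $A$ lies in the right orthogonal of $\Loc(B)$. Its base change is $D(B)/\Loc(B\otimes_AB)$, which is zero because $B$ is a retract of the $B$-module $B\otimes_AB$.
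\end{proof}

\end{document}
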